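# Quantum Geometric Langlands at Rational Levels on the Hitchin Moduli Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the quantum geometric Langlands equivalence, recently obtained at irrational levels, to rational levels, after localizing twisted D-modules on $\mathrm{Bun}_G$ to the semistable Higgs bundles. For every simple group and every curve the equivalence holds at all but finitely many levels. For a class of groups containing all exceptional, special orthogonal and symplectic simple groups, it holds at every nonzero level. For these groups every rational level is equivalent to level zero, so sheaves on irreducible local systems embed into twisted D-modules at every rational level.

## 1 Introduction

The subject of this paper is the quantum geometric Langlands correspondence at rational values of the level. We prove it for the part of the category of twisted D-modules that lives on the moduli of semistable Higgs bundles. Our starting point is the equivalence at one transcendental level, which we show can be specialized.

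Kapustin and Witten [KW07] obtained the correspondence from S-duality in $\mathcal N=4$ gauge theory. Their categories consist of branes on the Hitchin moduli space, and the level is acted on both by S-duality and by shifts of the $\theta$-angle. Elliott and Yoo [EY20] recovered the categories of twisted D-modules by quantizing a two-parameter family of twists, with the level appearing as the ratio $\lambda/\mu$. Both accounts predict a duality at every level, rational or not. We will use the two features just mentioned, the Hitchin moduli space and the shifts, as tools of proof.

### 1.1 Quantum Geometric Langlands

Let $X$ be a smooth projective connected complex curve of genus $g$. Let $G$ be a connected simple group, with finite center allowed. Write $G^\vee$ for its Langlands dual, $h^\vee$ for its dual Coxeter number and $r$ for its lacing number. Let $\mathcal L$ be the line bundle on $\mathrm{Bun}_G$ with fibers $\det R\Gamma(X,\mathfrak g_E)^{-1}$. For $c\in\mathbb C$, let $\mathrm D_c(\mathrm{Bun}_G)$ be the DG category of D-modules twisted by $\mathcal L^{c/2h^\vee}$. Since $\mathcal L$ has a square root, including the critical shift would not change this category.

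**Conjecture 1.1** ([Sto06], [Gai16], [EY20]). *For $c\neq0$ there is an equivalence $\mathrm D_c(\mathrm{Bun}_G)\simeq \mathrm D_{-1/rc}(\mathrm{Bun}_{G^\vee})$.*

The singular support of a twisted D-module lies in $T^*\mathrm{Bun}_G$, the stack of Higgs bundles.

**Definition 1.2.** An object of $\mathrm D_c(\mathrm{Bun}_G)$ is *unstable* if every coherent submodule of each of its cohomology sheaves, on every chart, has singular support consisting of unstable Higgs bundles. These objects form a subcategory $\mathrm D^{us}_c(\mathrm{Bun}_G)$. The *semistable category* is the quotient
$$\mathrm D^{ss}_c(\mathrm{Bun}_G)=\mathrm D_c(\mathrm{Bun}_G)/\mathrm D^{us}_c(\mathrm{Bun}_G).$$

**Remark 1.3.** This is the open piece of the Morse decomposition of McGerty and Nevins [MN14]. It is a full subcategory of $\mathrm D_c(\mathrm{Bun}_G)$ through the right adjoint of the quotient functor. For irrational $c$ it is the whole category (Proposition 4.4). It retains more than the restriction to semistable *bundles*, which is a further quotient.

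### 1.2 Review of Previous Work

Polishchuk and Rothstein [PR01] treated tori. Travkin [Tra11] proved a version for $\mathrm{GL}_N$ in characteristic $p$, at levels outside $\mathbb F_p$ and over an open part of the Hitchin base. We will use the following two theorems. The first is from a recent preprint.

**Theorem 1.4** ([OAI26, Theorem 1.1]). *For $c\in\mathbb C\setminus\mathbb Q$ there is a $\mathbb C$-linear equivalence $\mathrm D_c(\mathrm{Bun}_G)\simeq \mathrm D_{-1/rc}(\mathrm{Bun}_{G^\vee})$.*

The convention there differs from ours by the critical shift and the sign of $c$. Neither affects the statement. We use only the existence of the equivalence, not its construction.

**Theorem 1.5** ([GLC]). *There is an equivalence $\mathrm D_0(\mathrm{Bun}_G)\simeq\mathrm{IndCoh}_{\mathcal N}(\mathrm{Flat}_{G^\vee})$. It identifies the cuspidal category with $\mathrm{QCoh}(\mathrm{Flat}^{irr}_{G^\vee})$, the quasi-coherent sheaves on irreducible local systems.*

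At rational levels, Bogdanova has proved non-vanishing results for Whittaker coefficients [Bog25]. In the Betti setting she has constructed a quantum Langlands functor [Bog26], and Park has studied the metaplectic spectral action [Par26]. We know of no earlier equivalence at non-integral rational levels for a simple group in genus at least two. Microlocal decompositions of $\mathrm D(\mathrm{Bun}_G)$ are also discussed in [BPT26].

### 1.3 Goals of this Paper

We prove two results. The first applies to every group.

**Theorem A.** *For every $G$ and $X$ there is a finite set $\Sigma\subset\mathbb Q$ such that*
$$\mathrm D^{ss}_c(\mathrm{Bun}_G)\simeq \mathrm D^{ss}_{-1/rc}(\mathrm{Bun}_{G^\vee})\qquad\text{for all } c\in\mathbb C^\times\setminus\Sigma .$$

For the second, normalize the invariant form so that short coroots have square length $2$. Let $n_G$ be the least positive integer for which $n_G$ times this form is integral on the cocharacter lattice. Put $\nu=r\,n_G\,n_{G^\vee}$. The following groups and their duals have $\nu\le3$.

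| $\nu$ | Groups |
|---|---|
| 1 | $E_8$, $\mathrm{SO}_{2n}$ ($n\ge3$), $\mathrm{SL}_{m^2}/\mu_m$ ($m\geq2$) |
| 2 | $F_4$, $E_7$, $\mathrm{Sp}_{2n}$, $\mathrm{SO}_{2n+1}$, $\mathrm{Spin}_{4n}$ ($n\ge2$), $\mathrm{SL}_2$, $\mathrm{SL}_{2m^2}/\mu_m$ |
| 3 | $G_2$, $E_6$, $\mathrm{SL}_3$, $\mathrm{SL}_{3m^2}/\mu_m$ |

**Theorem B.** *Suppose that $\nu\le3$.*

1. *The equivalence of Theorem A exists for every $c\neq0$.*
2. *Let $c\in\mathbb Q$. Put $G^\sharp=G$ if $\nu$ divides the denominator of $c/n_G$, and $G^\sharp=G^\vee$ otherwise. Then $\mathrm D_c^{ss}(\mathrm{Bun}_G)\simeq\mathrm D_0^{ss}(\mathrm{Bun}_{(G^\sharp)^\vee})$.*
3. *For $c\in\mathbb Q$ there are fully faithful functors*
$$\mathrm{QCoh}(\mathrm{Flat}^{irr}_{G^\sharp})\hookrightarrow \mathrm D^{ss}_c(\mathrm{Bun}_G)\hookrightarrow \mathrm{IndCoh}_{\mathcal N}(\mathrm{Flat}_{G^\sharp}).$$

For simply connected $G$, the group $G^\sharp$ agrees with the twisted dual group of Finkelberg and Lysenko [FL10]. So (2) and (3) are a form of the metaplectic geometric Langlands correspondence. All the equivalences preserve compact objects with nilpotent singular support (Proposition 4.5).

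The argument has three steps.

1. We spread a generic equivalence out over a finitely generated ring. Toën's theorem for smooth proper categories [Toë08] does not apply, and the kernel of the identity functor need not be finitely generated as the level varies. Properness of the Hitchin map supplies the missing finiteness.
2. What spreads out is the subcategory generated by one compact object. We identify its fibers with the semistable categories by translating the level, in the spirit of the $\mathbb Z$-algebras of [GS05].
3. We remove the exceptional levels with the relations $(ST)^3=1$, $(ST)^4=1$ and $(ST)^6=1$ of the duality group.

**Remark 1.6.** We do not prove Conjecture 1.1 in full. At rational levels the unstable subcategories are nonzero, and we do not compare them. We make no claim about compatibility with Hecke functors, and the set $\Sigma$ is not effective.

### 1.4 Conventions

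Fix a countable algebraically closed field $k\subset\mathbb C$ over which $X$ is defined. Stacks and vector bundles are defined over $k$ unless stated otherwise. A complex of D-modules is *coherent* if it is bounded with coherent cohomology on charts. For an object $P$, we write $\mathrm{thick}(P)$ and $\langle P\rangle$ for the thick and the cocomplete subcategories that it generates, and $P^\perp$ for its right orthogonal.

## 2 Twisted D-modules in Families

We begin with facts that do not involve the Hitchin system. Let $U=[Y/H]$, where $Y$ is a smooth quasi-projective variety with a linearized action of a connected reductive group $H$. Every quasi-compact open substack of $\mathrm{Bun}_G$ has this form. Let $L$ be a line bundle on $U$. A *chart* is a smooth surjection $S\to U$ from an affine variety on which $L$ is trivial.

### 2.1 Recollections on Twisted D-modules

Let $R$ be a regular $k$-algebra of finite dimension, and let $a\in R$. Write $\mathrm D_a(U)_R$ for the DG category of left modules over the $R$-linear differential operators twisted by $L^a$. We omit $R$ when $R=\mathbb C$. The following facts are standard. See [DG13, §§6–8], and [OAI26, §2] for twistings; the coefficient ring plays no role in the proofs.

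**(D1)** A vector bundle $W$ gives an induced object with
$$R\mathrm{Hom}(\mathrm{ind}\,W,F)=R\Gamma(U,W^*\otimes F).$$
This functor of $F$ is continuous and has finite amplitude. On a chart, $\mathrm{ind}\,W$ is a finite Spencer complex in degrees $\le0$. The objects $\mathrm{ind}\,W$ are compact generators. Compact objects are coherent, and the converse holds when $U$ is a variety.

**(D2)** These constructions commute with change of $R$. Tensoring with $L^n$ is an equivalence from level $a$ to level $a+n$. It preserves singular support and takes $\mathrm{ind}\,W$ to $\mathrm{ind}(W\otimes L^n)$.

**(D3)** Verdier duality $\mathbb D$ is an anti-equivalence between compact objects at levels $a$ and $-a$. It preserves singular support and takes $\mathrm{ind}\,W$ to a shift of $\mathrm{ind}(W^*\otimes K_U^{-1})$. Continuous $R$-linear functors $\mathrm D_a(U)_R\to\mathrm D_{a'}(U')_R$ correspond to kernels in $\mathrm D_{-a,a'}(U\times U')_R$. The kernel $\mathbb DQ\boxtimes Q'$ gives $R\mathrm{Hom}(Q,-)\otimes_R Q'$. A kernel $\mathcal K$ sends $\mathrm{ind}\,W$ to a shift of $R\Gamma(U,\mathcal K\otimes W\otimes K_U)$. The kernel $\Delta_*$ of the identity is a shift of the direct image of $\mathcal O_U$ along the diagonal.

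### 2.2 Rings of Definition

Now let $a\in\mathbb C$ be transcendental over $k$. A *ring of definition* is a smooth finitely generated $k$-subalgebra $R\subset\mathbb C$ containing $a$, and any other level under discussion. These rings form a filtered system with union $\mathbb C$.

By Chevalley's theorem, all but finitely many complex numbers are the image of $a$ under some $k$-homomorphism $R\to\mathbb C$. So a property that holds over some $R$, and is stable under base change, holds at all but finitely many levels.

**Lemma 2.1.**

1. *If $F$ is coherent and $F'$ is bounded over $R$, then $\mathrm{Hom}(F_{\mathbb C},F'_{\mathbb C})=\operatorname{colim}_{R'\supset R}\mathrm{Hom}(F_{R'},F'_{R'})$.*
2. *Every coherent object over $\mathbb C$ has a coherent model over a ring of definition.*
3. *A morphism of coherent objects that is invertible over $\mathbb C$ is invertible after enlarging $R$. If $F$ and $Q$ are coherent and $F_{\mathbb C}\in\mathrm{thick}(Q_{\mathbb C})$, then $F\in\mathrm{thick}(Q)$ after enlarging $R$.*

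*Proof.* Compute $R\mathrm{Hom}$ as a totalization over the Čech nerve of a chart. On each term $F$ is perfect. The objects $F'\otimes_RR'$ are uniformly bounded below, since $R$ has finite global dimension. So the totalization commutes with the colimit, which gives (1).

Coherent modules in the heart are finitely presented and hence descend. Complexes then descend by (1) and induction on their length. Part (3) involves finitely many morphisms and identities between them, so it also follows from (1). ∎

### 2.3 The Diagonal

We replace $\Delta_*$ by a coherent model, using Bernstein's modules $\mathcal D[s]f^s$. At a complex level, write $\Delta_!\to\Delta_*$ for the map that forgets supports.

**Lemma 2.2.**

1. *At any complex level, the restriction of $\Delta_*$ to $U\times S$ is compact.*
2. *Over the polynomial ring $k[a]$ there are a coherent kernel $\mathcal E$ and a map $\varepsilon\colon\mathcal E\to\Delta_*$ with the following properties. For some integer $d>0$, the map $\varepsilon$ is invertible at every level $a_0\notin\frac1d\mathbb Z$. At every level, $\Delta_!\to\Delta_*$ factors through $\varepsilon$.*

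*Proof.* (1) Up to shift the restriction is $\gamma_*\mathcal O_S$, where $\gamma\colon S\to U\times S$ is the graph. The object $\gamma_!\mathcal O_S$ exists by holonomicity. It is compact because $\mathcal O_S$ is compact and $\gamma^!$ is continuous. Now apply $\mathbb D$.

(2) The diagonal is the quotient by $H\times H$ of the map $H\times Y\to Y\times Y$. Compactify $H$ equivariantly and resolve singularities equivariantly. This factors the map as an open immersion $j$ followed by a projective morphism $p$, with a smooth space in the middle and a normal crossings boundary $x_1\cdots x_l=0$.

Locally $j_*\mathcal O$ is $\mathcal O[x^{-1}]\,f^a$, where $f$ is a unit times $\prod x_i^{n_i}$. Let $\mathcal M$ be the submodule generated by the sections with at most simple poles. It is coherent and equivariant. Define $\varepsilon$ by applying $p_*$ to the inclusion $\mathcal M\subset j_*\mathcal O$, with the shift of (D3).

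After absorbing the unit into the derivations, we have
$$\partial_i(x^mf^a)=(m_i+n_ia)\,x^{m-e_i}f^a.$$
So $\mathcal M=j_*\mathcal O$ once these coefficients are inverted for all $m_i<0$. We can take for $d$ a positive common multiple of the nonzero $n_i$.

At any level $a_0$, the object $\mathcal M_{a_0}$ restricts to $\mathcal O$ on $H\times Y$. By adjunction, $j_!\mathcal O\to j_*\mathcal O$ factors through it. Apply $p_*$. ∎

**Lemma 2.3.** *There is a vector bundle $W_0$ such that, at every level transcendental over $k$, each object $P_n=\mathrm{ind}(W_0\otimes L^n)$ generates $\mathrm D_a(U)$.*

*Proof.* Fix one such level. By Lemma 2.2(1), $\Delta_*|_{U\times S}$ lies in $\mathrm{thick}(\mathbb D(\mathrm{ind}\,W_0)\boxtimes\mathcal D_S)$ for some $W_0$. It is the kernel of restriction to $S$. So an object of $P_0^\perp$ vanishes on $S$ and is zero. Automorphisms of $\mathbb C$ over $k$ give the same conclusion at every transcendental level. The statement for $P_n$ follows from (D2). ∎

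We write $P=P_0$.

**Lemma 2.4.** *At a complex level, every coherent object $F$ lies in $\langle F'\rangle$ for some compact object $F'\in\mathrm{thick}(F)$.*

*Proof.* Let $\pi\colon Y\to U$ be the projection. Since $H$ is connected, the untwisted D-module $\mathcal V=\pi_*\mathcal O_Y$ is a finite extension of shifts of $\mathcal O_U$. In particular it is dualizable. Put $F'=F\otimes\mathcal V^\vee$.

Up to shift, $R\mathrm{Hom}(F',-)=R\mathrm{Hom}_Y(\pi^*F,\pi^*-)$. This functor is continuous, so $F'$ is compact. If it vanishes on an object, then so does the corresponding functor on each $Y\times H^m$, and hence so does $R\mathrm{Hom}(F,-)$ by descent. Thus $F'^\perp\subset F^\perp$, which means that $F\in\langle F'\rangle$. ∎

## 3 Positivity on the Hitchin System

In this section we show that suitable open substacks of $T^*\mathrm{Bun}_G$ satisfy Serre's theorems relative to the Hitchin base $B$. We then pass to D-modules. We use the following facts about Higgs bundles.

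**(H1)** The canonical reductions of Higgs bundles define a $\Theta$-stratification, whose open stratum is the semistable locus [DP05], [HZ23, Theorem 1]. Write $\lambda(E)$ and $\lambda(E,\phi)$ for the Harder–Narasimhan types of a bundle and of a Higgs bundle. Let $G_i$ be a standard maximal parabolic, with fundamental weight $\omega_i$. The $\omega_i$-degree of a $G_i$-reduction is at most $\langle\omega_i,\lambda(E)\rangle$. If $\phi$ preserves the reduction, it is at most $\langle\omega_i,\lambda(E,\phi)\rangle$. These bounds follow from the Harder–Narasimhan filtration of the bundle associated to a highest weight representation.

**(H2)** The semistable locus has a good moduli space, projective over $B$. A positive power of $\mathcal L$ descends to an ample line bundle on it [Fal93], [Sim94]. In Simpson's construction, pulled back along the finite map induced by the adjoint representation, the polarization is a positive multiple of $\mathcal L$.

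From now on $L$ is a positive power of $\mathcal L$ that descends to a very ample line bundle relative to $B$. The parameter $a$ of Section 2 is then a fixed positive rational multiple of $c$.

### 3.1 Truncations

Choose a rational coweight $\theta$ with $\langle\alpha_i,\theta\rangle\ge\max(2g-2,0)$ for every simple root $\alpha_i$. Let $U\subset\mathrm{Bun}_G$ be the quasi-compact open substack where $\lambda(E)\le\theta$, as in [DG15]. Let $\mathcal X$ be the classical stack of Higgs bundles lying over $U$.

**Lemma 3.1.** *We have $\lambda(E)\le\theta$ if and only if $\lambda(E,\phi)\le\theta$. So $\mathcal X$ is a finite union of $\Theta$-strata, and it contains the whole semistable locus $\mathcal X^{ss}$.*

*Proof.* Let $\lambda\not\le\theta$ be dominant. Choose $i$ maximizing $t=\langle\omega_i,\lambda-\theta\rangle/\langle\omega_i,\rho^\vee\rangle$, so that $t>0$. Then $t\rho^\vee-(\lambda-\theta)$ is a non-negative combination of the simple coroots other than $\alpha_i^\vee$. Pairing with $\alpha_i$ gives
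$$\langle\alpha_i,\lambda\rangle\ge\langle\alpha_i,\theta\rangle+t>\max(2g-2,0).$$
So a canonical reduction of type $\lambda$ induces a $G_i$-reduction of degree $\langle\omega_i,\lambda\rangle>\langle\omega_i,\theta\rangle$.

If $\lambda=\lambda(E,\phi)$, then (H1) gives $\lambda(E)\not\le\theta$. If $\lambda=\lambda(E)$, then all slopes of $(\mathfrak g/\mathfrak g_i)_E$ are less than $2-2g$. Every Higgs field therefore preserves the reduction, and (H1) gives $\lambda(E,\phi)\not\le\theta$. ∎

In particular, objects supported outside $U$ are unstable. Restriction therefore identifies $\mathrm D^{ss}_c(\mathrm{Bun}_G)$ with $\mathrm D^{ss}_a(U)=\mathrm D_a(U)/\mathrm D_a^{us}(U)$.

### 3.2 A Vanishing Theorem

The next statement is a form of Teleman's quantization theorem [Tel00], [HL15]. We include a proof because we need it for arbitrary coherent sheaves on a singular stack.

**Proposition 3.2.** *Let $A$ be a finitely generated algebra over $k$ or $\mathbb C$, and let $\mathcal F$ be a coherent sheaf on $\mathcal X_A$. For $n\gg0$ the map*
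$$R\Gamma(\mathcal X_A,\mathcal F\otimes L^n)\to R\Gamma(\mathcal X_A^{ss},\mathcal F\otimes L^n)$$
*is an isomorphism. Both sides lie in degree zero and are finitely generated over $\mathcal O(B)\otimes A$.*

*Proof.* Pushforward to a good moduli space is exact and preserves coherence. So the assertions about the right-hand side follow from (H2) and Serre's theorems.

By Lemma 3.1 we can remove the unstable strata one at a time. Let $[V/H]\subset\mathcal X_A$ be open, and let $[Z/H]$ be a closed connected stratum in it. We must show that $R\Gamma_Z(V,\mathcal F\otimes L^n)^H=0$ for $n\gg0$.

By [HL14, §1.4] the stratum has the following form. There are a cocharacter $\beta$ of $H$, a union $V^0$ of components of its fixed locus, and the attracting scheme $V^+$ of $V^0$. The scheme $V^+$ is affine over $V^0$, and $Z=H\times^{H^+}V^+$ for the parabolic $H^+$ of $\beta$. Let $N^+$ be the unipotent radical of $H^+$ and $N^-$ its opposite.

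Local functions on $V^+$ have weights $\le0$, and $(\mathfrak n^+)^*$ has negative weights. On a stratum of type $\lambda$, Riemann–Roch shows that the weight of $L$ along $V^0$ is a positive multiple of $-\sum_\alpha\langle\alpha,\lambda\rangle^2$. It is therefore negative.

Each of the finitely many sheaves $\mathcal H^j_Z(\mathcal F)$ is a filtered union of finite extensions of equivariant coherent sheaves $\mathcal G$ on $Z$. Suppose that the fibers of all these $\mathcal G$ along $V^0$ have weights at most $w$. By the graded Nakayama lemma, so do their sections over the preimages in $V^+$ of affine open subsets of $V^0$. The complex $R\Gamma([Z/H],\mathcal G\otimes L^n)$ is computed by the Levi invariants in
$$R\Gamma(V^+,\mathcal G\otimes L^n)\otimes\Lambda^\bullet(\mathfrak n^+)^*.$$
For $n>w$ all weights here are negative, so it vanishes. It remains to find $w$, and we may work near a point $x\in V^0$.

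The map $N^-\times V^+\to Z$ is an open immersion, so $\mathfrak n^-$ injects into $T_xV$. Choose homogeneous functions $f_1,\dots,f_e$ near $x$ whose differentials give a basis of $(\mathfrak n^-)^*$. They have positive weights, so they vanish on $V^+$. Let $V'$ be their common zero scheme.

The $f_i$ have independent differentials along the orbit of $x$, so $V'\to[V/H]$ is smooth at $x$. The map $(u,v)\mapsto(f(uv),v)$ from $N^-\times V^+$ to $\mathbb A^e\times V^+$ is étale at $(1,x)$. Hence $Z\cap V'=V^+$ near $x$.

After shrinking, $V'=\operatorname{Spec}C$ is $\beta$-stable, and $Z\cap V'$ is cut out by the ideal $I=(C_{>0})$. The pullback of $\mathcal H_Z^j(\mathcal F)$ is then $H^j_I(M)$ for a finitely generated graded module $M$.

Write $C$ as a quotient of a polynomial ring on variables $y$ of positive weight and $z$ of non-positive weight. The local cohomology of this polynomial ring along $y=0$ is spanned by monomials with negative exponents in $y$ and non-negative exponents in $z$. Its weights are at most zero. Since $M$ has a finite graded free resolution, the weights of $H^j_I(M)$ are bounded above. The same bound applies to its subquotients and to their fibers. ∎

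### 3.3 Consequences for D-modules

Let $R$ be $\mathbb C$ or a ring of definition. Let $\mathcal A$ be either $R$ or $\mathcal D_{S'}\otimes R$, for a smooth affine variety $S'$. Let $\mathcal M$ be a twisted D-module on $U$ with a commuting action of $\mathcal A$, coherent for the two actions together.

Choose an $\mathcal O$-coherent generating subsheaf. Filter $\mathcal M$ by the order of differential operators along $U$, giving $\mathcal A$ order zero. Then $\mathrm{gr}\,\mathcal M$ is a finitely generated graded module over $\mathcal O_{\mathcal X}\otimes\mathcal A$.

**Proposition 3.3.** *Fix a vector bundle $W$. For $n\gg0$, the sheaf $\mathcal M\otimes W\otimes L^n$ has no higher cohomology on $U$, and*
$$\mathrm{gr}\,H^0(U,\mathcal M\otimes W\otimes L^n)=H^0(\mathcal X^{ss},\mathrm{gr}\,\mathcal M\otimes W\otimes L^n).$$
*This graded module is finitely generated over $\mathcal O(B)\otimes\mathcal A$.*

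*Proof.* Give $\mathrm{gr}\,\mathcal M$ a good filtration in the $\mathcal A$-direction, compatible with its grading. The associated graded sheaf is coherent on $\mathcal X\times\operatorname{Spec}\mathrm{gr}\,\mathcal A$, so Proposition 3.2 applies to it. Both filtrations are exhaustive and bounded below, and cohomology commutes with filtered colimits. The conclusions therefore pass first to $\mathrm{gr}\,\mathcal M$ and then to $\mathcal M$. ∎

**Corollary 3.4.** *Let $\mathcal M$ be a coherent module in the heart of $\mathrm D_{a_0}(U)$, where $a_0\in\mathbb C$.*

1. *If $\mathcal M$ is unstable, then for each $W$ we have $R\Gamma(U,\mathcal M\otimes W\otimes L^n)=0$ for $n\gg0$.*
2. *There is a vector bundle $W$ over $k$ such that, for every $n\gg0$, some map $\mathrm{ind}(W\otimes L^{-n})^{\oplus m}\to\mathcal M$ has unstable cokernel on $\mathcal H^0$.*
3. *The semistable part of the singular support of $\mathcal M$ is nilpotent if and only if, for each $W$, the space $H^0(U,\mathcal M\otimes W\otimes L^n)$ is finite-dimensional for $n\gg0$.*

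*Proof.* Part (1) is immediate from Proposition 3.3.

For (2), choose $W$ surjecting onto the generating subsheaf. Then $\mathrm{gr}\,\mathcal M$ is a quotient of the pullback of $W$. Since $L^n$ is globally generated on $\mathcal X^{ss}$, finitely many homogeneous maps $W\otimes L^{-n}\to\mathrm{gr}\,\mathcal M$ generate it there. They lift to $\mathcal M$ by Proposition 3.3. The cokernel has no singular support in $\mathcal X^{ss}$.

For (3), a finitely generated graded $\mathcal O(B)$-module is finite-dimensional exactly when it is supported at $0\in B$. Apply this to the sections in Proposition 3.3, and use the generating sections from (2) for the converse. ∎

The following consequence provides the finiteness that lets us specialize functors.

**Proposition 3.5.** *Let $\mathcal K$ be a coherent kernel on $U\times U'$ over a ring of definition $R$, and let $\Phi_R$ be its functor. Suppose that $\Phi_{\mathbb C}$ preserves compact objects. For $n\gg0$ there is a nonzero $f\in R$ such that $\Phi_R(P_n)$ is coherent over $R[1/f]$.*

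*Proof.* Restrict to a chart $S'$ of $U'$ and put $\mathcal A=\mathcal D_{S'}\otimes R$. By (D3) and Proposition 3.3, for $n\gg0$ the cohomology modules of $\Phi_R(P_n)$ are the finitely many $\mathcal A$-modules
$$M=H^0\big(U,\mathcal H^i(\mathcal K)\otimes W_0\otimes K_U\otimes L^n\big).$$
Each has a filtration by submodules with $\mathrm{gr}\,M$ finitely generated over the Noetherian ring $\mathcal O(B)\otimes\mathcal A$. In particular each $\mathrm{gr}_jM$ is finitely generated over $\mathcal A$.

By hypothesis $M_{\mathbb C}$ is finitely generated over $\mathcal A_{\mathbb C}$, so its filtration is eventually constant. Hence $\mathrm{gr}_{>j}M$ is $R$-torsion for some $j$. This submodule is finitely generated over $\mathcal O(B)\otimes\mathcal A$, so a single nonzero $f\in R$ kills it. Then $M[1/f]$ is finitely generated over $\mathcal A[1/f]$. ∎

## 4 Specializing the Level

We can now carry out the first two steps of Section 1.3. Let $U$ and $U'$ be truncations as in Section 3.1, for two simple groups. Let $P$ and $P'$ be the objects given by Lemma 2.3, and let $S$ and $S'$ be charts.

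### 4.1 Spreading Out an Equivalence

Let $a,a'\in\mathbb C$ be transcendental over $k$. Let $\Phi\colon\mathrm D_a(U)\to\mathrm D_{a'}(U')$ be a $\mathbb C$-linear equivalence.

**Lemma 4.1.** *The kernel $\mathcal K$ of $\Phi$ is coherent. For any coherent model of $\mathcal K$, the following hold after enlarging $R$.*

1. *The restriction $\mathcal K|_{U\times S'}$ lies in $\mathrm{thick}(\mathbb DP\boxtimes\mathcal D_{S'})$. Consequently $\Phi_R$ kills $P^\perp$ and has finite amplitude, also after tensoring with the identity functor of another stack.*
2. *The object $\Phi_R(P)$ lies in $\mathrm{thick}(P')$.*

*Proof.* Let $\Phi^\vee\colon\mathrm D_{-a'}(U')\to\mathrm D_{-a}(U)$ be the dual equivalence. Then
$$\mathcal K|_{U\times S'}=(\Phi^\vee\otimes\mathrm{id})(\Delta_*|_{U'\times S'}).$$
This is compact by Lemma 2.2(1), so $\mathcal K$ is coherent. Over $\mathbb C$ the object $\mathbb DP\boxtimes\mathcal D_{S'}$ is a compact generator. Lemma 2.1 now gives the first assertion of (1), and the others follow from (D1) and (D3).

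For (2), choose $n$ as in Proposition 3.5, so that $\Phi_R(P_n)$ is coherent after enlarging $R$. Over $\mathbb C$ we have $\Phi(P_n)\in\mathrm{thick}(P')$ and $P\in\mathrm{thick}(P_n)$. By Lemma 2.1(3), both statements hold after enlarging $R$ again. ∎

Let $E$ be the functor with kernel $\mathcal E$. At a transcendental level $\mathcal E$ is a coherent model of the identity, so Lemma 4.1 applies to it. Together with Lemma 2.1(3), this gives a ring of definition over which

$$E\text{ has finite amplitude},\qquad E(P^\perp)=0,\qquad \varepsilon\colon E(P)\xrightarrow{\ \sim\ }P. \tag{4.1}$$

The same properties hold at all but finitely many complex levels, since the inclusion in Lemma 4.1(1) and the last isomorphism are stable under base change.

**Theorem 4.2.** *Over some ring of definition there is an $R$-linear equivalence $\langle P\rangle_R\simeq\langle P'\rangle_R$ extending $\Phi$.*

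*Proof.* Let $\Psi=\Phi^{-1}$. Choose coherent models of the kernels of $\Phi$ and $\Psi$ satisfying Lemma 4.1, and arrange that (4.1) holds on both stacks. Then $\Phi_R$ and $\Psi_R$ restrict to functors between $\langle P\rangle_R$ and $\langle P'\rangle_R$.

The kernel of $\Psi_R\Phi_R$ is $(\mathrm{id}\otimes\Psi_R)(\mathcal K)$, which is bounded by Lemma 4.1(1). Over $\mathbb C$ it is isomorphic to $\mathcal E$. By Lemma 2.1(1), after enlarging $R$ this isomorphism comes from a morphism of kernels $\eta\colon\mathcal E\to(\mathrm{id}\otimes\Psi_R)(\mathcal K)$. We obtain natural transformations
$$\mathrm{id}\xleftarrow{\ \varepsilon\ }E\xrightarrow{\ \eta\ }\Psi_R\Phi_R .$$

Evaluated on $P$, these are morphisms of compact objects that are invertible over $\mathbb C$. After enlarging $R$ they are invertible on $P$, and hence on $\langle P\rangle_R$. The same argument applies to $\Phi_R\Psi_R$. ∎

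### 4.2 The Fibers

The fiber of $\langle P\rangle_R$ along a homomorphism $R\to\mathbb C$ with $a\mapsto a_0$ is $\langle P\rangle\subset\mathrm D_{a_0}(U)$. Indeed, both are the category of modules over $R\mathrm{End}(P)\otimes_R\mathbb C$. We now identify this category.

By Lemmas 2.1 and 2.3, there is a finite set $\Xi\subset\mathbb C$ outside which $\langle P_0\rangle=\langle P_1\rangle$ and (4.1) holds. Call a level $a_0$ *large* if $a_0+\mathbb Z_{\ge0}$ does not meet $\Xi$. Every level has a large integer translate.

**Theorem 4.3.**

1. *At a large level, $P^\perp=\mathrm D^{us}_{a_0}(U)$, and $E$ is the projection onto $\langle P\rangle$.*
2. *At every level, $\mathrm D^{us}_{a_0}(U)$ is generated by objects that are compact in $\mathrm D_{a_0}(U)$.*
3. *At all but finitely many levels, the quotient functor $\langle P\rangle\to\mathrm D^{ss}_{a_0}(U)$ is an equivalence.*

*Proof.* (1) By (D2), the object $P_{-n}$ at level $a_0$ corresponds to $P_0$ at level $a_0+n$. Since $a_0$ is large,
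$$\langle P_{-n}\rangle=\langle P\rangle\qquad\text{for all }n\ge0. \tag{4.2}$$
For a fixed vector bundle $W$, Lemmas 2.1 and 2.3 show that $\mathrm{ind}\,W\in\langle P\rangle$ at all but finitely many levels. Applying this at the levels $a_0+n$ gives
$$\mathrm{ind}(W\otimes L^{-n})\in\langle P\rangle\qquad\text{for }n\gg0. \tag{4.3}$$

Let $\mathcal M$ be a coherent unstable module. Corollary 3.4(1) shows that $R\mathrm{Hom}(P_{-n},\mathcal M)=0$ for $n\gg0$. By (4.2), $\mathcal M\in P^\perp$. The functor $R\mathrm{Hom}(P,-)$ is continuous and has finite amplitude, so every unstable object lies in $P^\perp$.

For the reverse inclusion, start with a compact object $Q=C_0$. Given a compact $C_j$, let $m$ be the highest degree in which its cohomology is not unstable. If there is none, stop. Otherwise apply Corollary 3.4(2) to $\mathcal H^m(C_j)$. For $n\gg0$ the resulting map lifts to a map
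$$\mathrm{ind}(W\otimes L^{-n})^{\oplus l}[-m]\to C_j,$$
by the vanishing in Proposition 3.3 for the cohomology sheaves of $C_j$. Its source lies in $\langle P\rangle$ by (4.3). Let $C_{j+1}$ be the cone. Its cohomology is unchanged above degree $m$ and is unstable in degree $m$.

In each degree the cohomology of the $C_j$ stabilizes. So $C=\operatorname{colim}C_j$ has coherent unstable cohomology, and there is a triangle
$$N\to Q\to C,\qquad N\in\langle P\rangle,\quad C\in \mathrm D^{us}_{a_0}(U)\subset P^\perp .$$
Thus the projection onto $P^\perp$ sends compact objects to unstable objects. It is continuous because $P$ is compact, so it sends all objects to unstable objects. Hence $P^\perp=\mathrm D^{us}_{a_0}(U)$.

For any $Q$, with projections $N$ and $C$, (4.1) gives $E(Q)\simeq E(N)\simeq N$. This proves (1).

(2) By (D2) we may assume that $a_0$ is large. For compact $Q$, the object $N=E(Q)$ is bounded by (4.1). So $C$ is bounded, and hence coherent. These objects $C$ generate $P^\perp$. By Lemma 2.4 we can replace each of them by a compact unstable object.

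(3) At large levels this follows from (1). The object $\mathbb DP$ is a shift of $\mathrm{ind}(W_0^*\otimes K_U^{-1})$, which also satisfies Lemma 2.3. It has its own finite set $\Xi'$ and its own notion of a large level.

By (2) and [Nee92], the compact objects of $\mathrm D^{ss}_{a_0}(U)$ form the idempotent completion of the quotient of the compact objects by the unstable ones. Verdier duality therefore exchanges the compact objects of $\mathrm D^{ss}_{a_0}(U)$ and $\mathrm D^{ss}_{-a_0}(U)$. It also exchanges $\mathrm{thick}(P)$ and $\mathrm{thick}(\mathbb DP)$. So (3) holds whenever $-a_0$ is large for $\mathbb DP$.

A level covered by neither case lies in both $\Xi-\mathbb Z_{\ge0}$ and $-\Xi'+\mathbb Z_{\ge0}$. This intersection is finite. ∎

### 4.3 Properties of the Semistable Category

We first compare the semistable category with the full one. For irrational levels, the reduction to a quasi-compact open substack is also proved in [OAI26, §2].

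**Proposition 4.4.** *If $a_0\notin\frac1d\mathbb Z$, then $\mathrm D^{us}_{a_0}(U)=0$. For irrational $c$ we have $\mathrm D_c(\mathrm{Bun}_G)=\mathrm D_c(U)=\mathrm D^{ss}_c(\mathrm{Bun}_G)$.*

*Proof.* Translate so that $a_0$ is large. Then $E$ kills the unstable objects by Theorem 4.3(1), while $E\simeq\mathrm{id}$ by Lemma 2.2(2). For irrational $c$ this applies to every truncation, and the truncations exhaust $\mathrm{Bun}_G$. ∎

**Proposition 4.5.** *A compact object $F$ of $\mathrm D^{ss}_c(\mathrm{Bun}_G)$ has nilpotent singular support on $\mathcal X^{ss}$ if and only if $R\mathrm{Hom}(Q,F)$ is finite-dimensional for every compact $Q$. So every $\mathbb C$-linear equivalence of semistable categories preserves these objects.*

*Proof.* Translate to a large level and represent $F$ by an object of $\mathrm{thick}(P)$. For $n\gg0$, (4.3) shows that morphisms from $\mathrm{ind}(W\otimes L^{-n})$ to $F$ in the quotient are computed by $R\Gamma(U,F\otimes W^*\otimes L^n)$. By (4.2), each $P_{-n}$ generates the quotient. Now apply Proposition 3.3 and Corollary 3.4(3) to the cohomology sheaves of $F$. ∎

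**Proposition 4.6.** *The functor $\mathrm D_0(\mathrm{Bun}_G)\to\mathrm D_0^{ss}(\mathrm{Bun}_G)$ is fully faithful on the cuspidal subcategory.*

*Proof.* We use two results about untwisted D-modules.

- For $\theta$ large enough, each cuspidal object is the $*$-extension of its restriction to $U$ [DG16].
- The map $\Delta_!\to\Delta_*$, which compares the pseudo-identity with the naive one, induces an isomorphism on cuspidal objects [Gai17, §§2–3].

By the first, restriction to $U$ is fully faithful on cuspidal objects. Let $F$ be such a restriction. By the second, the map of kernels $\Delta_!\to\Delta_*$ on $U\times U$ gives an isomorphism when evaluated on $F$.

Translate to a large integer level. By Lemma 2.2(2), this isomorphism factors through $E(F)$. So $F$ is a retract of $E(F)$, which lies in $\langle P\rangle$. The quotient functor is fully faithful on $\langle P\rangle$ by Theorem 4.3(1). ∎

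## 5 Application to Quantum Geometric Langlands

We now apply Section 4 to a pair of Langlands dual groups. Let $U$ and $U'$ be truncations of $\mathrm{Bun}_G$ and $\mathrm{Bun}_{G^\vee}$.

### 5.1 Almost All Levels

*Proof of Theorem A.* Choose $c_*\in\mathbb C$ transcendental over $k$. Theorem 1.4 and Proposition 4.4 give an equivalence $\mathrm D_{c_*}(U)\simeq\mathrm D_{-1/rc_*}(U')$. By Theorem 4.2 it extends to an equivalence $\langle P\rangle_R\simeq\langle P'\rangle_R$, over a ring of definition containing $c_*^{\pm1}$.

For all but finitely many $c\in\mathbb C^\times$ there is a $k$-homomorphism $R\to\mathbb C$ with $c_*\mapsto c$. Base change along it identifies $\langle P\rangle$ at level $c$ with $\langle P'\rangle$ at level $-1/rc$. After excluding finitely many more values, Theorem 4.3(3) identifies these with the two semistable categories.

Any excluded irrational value is covered by Theorem 1.4 and Proposition 4.4. ∎

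At levels with large numerator and denominator, no quotient is needed.

**Corollary 5.1.** *Given truncations $U$ and $U'$, there is an integer $M$ such that*
$$\mathrm D_c(U)\simeq\mathrm D_{-1/rc}(U')$$
*for every $c=p/q$ in lowest terms with $|p|,q>M$.*

*Proof.* For $M$ large, such a level lies outside $\Sigma$, and Proposition 4.4 applies on both sides. ∎

### 5.2 The Duality Group

By the description of $\mathrm{Pic}(\mathrm{Bun}_G)$ in [BH10, Theorem 5.3.1], each component of $\mathrm{Bun}_G$ carries a line bundle of level $n_G$. That is, its $2h^\vee$-th power differs from $\mathcal L^{n_G}$ by a torsion line bundle. Tensoring with it shifts the level by $n_G$ and preserves singular support. For $u\in\mathbb Q$, put
$$\mathcal C(u)=\mathrm D^{ss}_{n_Gu}(\mathrm{Bun}_G),\qquad \mathcal C^\vee(u)=\mathrm D^{ss}_{n_{G^\vee}u}(\mathrm{Bun}_{G^\vee}).$$
Both depend only on $u$ modulo $\mathbb Z$.

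Call $u\neq0$ *good* if $\mathcal C(u)\simeq\mathcal C^\vee(-1/\nu u)$ and $\mathcal C^\vee(u)\simeq\mathcal C(-1/\nu u)$. By Theorem A, all but finitely many $u$ are good. Also, $u$ is good exactly when $-1/\nu u$ is good.

If $\nu=1$, then $r=1$ and both the cocharacter lattice and its dual are integral. They are therefore equal, so $G\cong G^\vee$ and $\mathcal C=\mathcal C^\vee$.

*Proof of Theorem B.* (1) It is enough to show that every positive rational $u=p/q$, written in lowest terms, is good. Put $v_1=u+1$ and $v_{j+1}=1-1/\nu v_j$. We use the following initial terms of this sequence.

| $\nu$ | $v_1,\dots,v_l$ |
|---|---|
| 1 | $\dfrac{p+q}{q},\ \dfrac{p}{p+q}$ |
| 2 | $\dfrac{p+q}{q},\ \dfrac{2p+q}{2p+2q},\ \dfrac{p}{2p+q}$ |
| 3 | $\dfrac{p+q}{q},\ \dfrac{3p+2q}{3p+3q},\ \dfrac{2p+q}{3p+2q},\ \dfrac{3p+q}{6p+3q},\ \dfrac{p}{3p+q}$ |

In each case $-1/\nu v_l=-1/\nu u-1$. Suppose that $v_1,\dots,v_l$ are good. Alternating shifts with dualities gives
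$$\mathcal C(u)\simeq\mathcal C(v_1)\simeq\mathcal C^\vee(v_2)\simeq\mathcal C(v_3)\simeq\cdots\simeq\mathcal C^\vee(-1/\nu u).$$
Here we use that $l$ is odd when $\nu=2,3$, and that $\mathcal C=\mathcal C^\vee$ when $\nu=1$. The same chain exists with the groups exchanged. So $u$ is good.

Define the height of a positive rational number to be the sum of its numerator and denominator in lowest terms. In each fraction in the table, the common factor divides the determinant of the two linear forms, which is $1$ or $\nu$. When the determinant is $1$, the height clearly exceeds $p+q$. In the three other cases it is at least
$$\tfrac12(4p+3q),\qquad\tfrac13(6p+5q),\qquad\tfrac13(9p+4q)$$
respectively, and again exceeds $p+q$.

So a positive $u$ that is not good would produce another one of greater height. Only finitely many are not good, so there are none. For $\nu=1$, this is an induction along the Calkin–Wilf tree [CW00].

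(2) Start with $u=c/n_G$. Shift it so that $u=p/q$ in lowest terms with $|p|\le q/2$. If $p\neq0$, replace $u$ by $-1/\nu u$, exchange the groups, and repeat. By (1) the category does not change.

If $\nu\nmid q$, the new denominator is $\nu|p|$. If $\nu\mid q$, it is $|p|$. Since $\sqrt\nu<2$, in both cases the quantity $q/\sqrt{\gcd(\nu,q)}$ strictly decreases. Its values form a discrete set, so the process ends at $u=0$.

For $\nu=2,3$, each step changes whether $\nu$ divides the denominator, and the final denominator is $1$. The number of exchanges is therefore odd exactly when $\nu$ divides the initial denominator. We end at $\mathrm D_0^{ss}(\mathrm{Bun}_{G^\vee})$ in that case, and at $\mathrm D_0^{ss}(\mathrm{Bun}_G)$ otherwise. For $\nu=1$ the two agree.

(3) By (2) we may work at level zero, for the group $(G^\sharp)^\vee$. Theorem 1.5 and Proposition 4.6 give the first functor. Theorem 1.5 and the right adjoint of the quotient functor give the second. ∎

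**Example 5.2.** Let $G=\mathrm{SL}_2$ and $c=p/q$ in lowest terms. Then $\mathrm D^{ss}_c(\mathrm{Bun}_{\mathrm{SL}_2})$ depends, up to equivalence, only on the parity of $q$. The category $\mathrm D_c(\mathrm{Bun}_{\mathrm{SL}_2})$ contains $\mathrm{QCoh}(\mathrm{Flat}^{irr}_{\mathrm{PGL}_2})$ as a full subcategory when $q$ is odd. It contains $\mathrm{QCoh}(\mathrm{Flat}^{irr}_{\mathrm{SL}_2})$ when $q$ is even.

**Remark 5.3.** For $\nu\ge4$, the transformations $u\mapsto u+1$ and $u\mapsto-1/\nu u$ generate a free product. There is then no relation with which to bypass an exceptional level. Extending Theorem B to these groups by our method would require Theorem 1.4 for the theories with discrete $\theta$-angles.
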